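\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Maximal subdiagonality by orthogonal projection]%
{Maximal subdiagonality in $\sigma$-finite algebras by orthogonal projection}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Labuschagne showed that, for an analytically conditioned subalgebra of a $\sigma$-finite von Neumann algebra, maximal subdiagonality is equivalent to a Beurling type property of invariant subspaces, and also to $L^2$-density together with the unique normal state extension property. We give a short proof, based on a single orthogonal projection in $L^2(M)\oplus L^2(M)$. It uses neither the Haagerup reduction theorem nor the finite case of the result, and needs no determinant or factorisation theorem.

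Along the way we find that every weak*-closed subdiagonal algebra is maximal, which answers a question of Arveson.
\end{abstract}

\maketitle

\section{Background and Introduction}

The function theory of the 1960s showed that many theorems about $H^\infty$ of the disk depend on one fact only, namely that $H^\infty+\overline{H^\infty}$ is weak*-dense in $L^\infty$. In the abstract setting of Srinivasan and Wang \cite{SW}, several of these theorems are even equivalent to this density. Arveson's subdiagonal algebras \cite{AIOA} provide the noncommutative framework for such results. Blecher and Labuschagne established the corresponding equivalences for finite von Neumann algebras (\cite{BL1}, \cite{BL-Beurling}), and Labuschagne carried two of them over to $\sigma$-finite algebras in \cite[Theorem 3.4]{Lab}. Our purpose is to give an elementary proof of that result, which appears below as Theorem \ref{main}.

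The difficult implication is the one which recovers weak*-density from $L^2$-density and the unique normal state extension property. In \cite{Lab} both hypotheses are lifted to a crossed product, and then passed down to the finite subalgebras supplied by the Haagerup reduction theorem \cite{HJX}, where the finite case applies. That case in turn rests on an adaptation of Exel's maximality argument \cite{Exel}, on a factorisation theorem, and on the Fuglede--Kadison determinant (see \cite{BL1}, \cite{BLsurvey}). The later treatment by Labuschagne and Xu \cite[\S 11]{LX}, which also covers weights, follows the same route.

We work in the given algebra throughout, and apply one lemma (Lemma \ref{proj}) twice. The first application shows that an operator which can be approximated from the subalgebra $A$ in $L^2$ already belongs to $A$. The second produces, for any positive operator $x$, contractions $c_t$ tending strongly to $1$ with $xc_t\in A+A^*$. This gives the required density.

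The idea of projecting a vector so as to obtain one whose modulus lies in the diagonal goes back to Helson and Lowdenslager \cite{HL}, and is central to \cite{AIOA}, \cite{Exel} and \cite{BL1}. The tracial forerunners of Proposition \ref{bounded} are Exel's theorem and Saito's result \cite{Saito} on bounded elements of invariant subspaces. The operator $c_t$ solves the Toeplitz equation familiar from spectral factorisation. The steps we have not seen elsewhere are the rescaling in the proof of Proposition \ref{bounded}, and the passage from $c_t$ directly to weak*-density. For the two easier implications we follow \cite{BL-Beurling} and \cite{Lab}, and give the arguments in full.

We now fix notation. Let $\varphi$ be a faithful normal state on a von Neumann algebra $M$, and let $A$ be a weak*-closed unital subalgebra of $M$. Our standing assumption is that there is a normal conditional expectation $\E$ of $M$ onto $\D=A\cap A^*$ which preserves $\varphi$ and is multiplicative on $A$. Then $A_0=A\cap\ker\E$ is an ideal of $A$ on which $\varphi$ vanishes, and $A=\D+A_0$. As in \cite{Lab}, $A$ is \emph{analytically conditioned} if also $\sigma_t^\varphi(A)=A$ for all real $t$, and such an algebra is called \emph{maximal subdiagonal} if $A+A^*$ is weak*-dense in $M$. (Corollary \ref{max} confirms that it is then maximal in the literal sense.)

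We write $L^p(M)$ for the Haagerup spaces, $tr$ for the trace functional on $L^1(M)$, $h\in L^1(M)$ for the density of $\varphi$, and $[S]_2$ for the closed linear span of $S\subset L^2(M)$. Put
$$\cH^2(A)=[h^{1/2}A]_2,\qquad \cH^2_0(A)=[h^{1/2}A_0]_2 .$$
Thus $\cH^2_0(A)$ is the kernel in $\cH^2(A)$ of the $L^2$-extension of $\E$. A \emph{right invariant subspace} is a closed subspace $X$ of $L^2(M)$ with $XA\subset X$, and its \emph{right wandering subspace} is $W=X\ominus[XA_0]_2$. Finally, $A$ has the \emph{unique normal state extension property} if
\begin{equation}\tag{U}
f\in L^1(M)^+\ \text{ and }\ tr(fA_0)=0\quad\Longrightarrow\quad f\in L^1(\D).
\end{equation}

\section{Invariant subspaces and the unique normal state extension property}

Modular invariance of $A$ is not assumed in this section. We begin by listing the facts about $L^p$-spaces that we need.

\begin{remark}\label{facts}
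The following are standard; see \cite{Tp}, and \cite{HJX} for expectations.
\begin{itemize}
\item[(a)] The map $f\mapsto tr(f\,\cdot)$ identifies $L^1(M)$ with $M_*$ as an ordered Banach space. The space $L^2(M)$, with $\langle\xi,\eta\rangle=tr(\eta^*\xi)=tr(\xi\eta^*)$, is the Hilbert space of the standard form of $M$. By polar decomposition, each element of $L^1(M)$ is a product of two elements of $L^2(M)$.
\item[(b)] Both $Mh^{1/2}$ and $h^{1/2}M$ are dense in $L^2(M)$. In particular, if $\xi\in L^2(M)$ and $h^{1/2}\xi=0$, then $\xi=0$.
\item[(c)] If $\xi\in L^2(M)$ and $\xi^*\xi\leq h$, then $\xi=ch^{1/2}$ for a contraction $c\in M$. Indeed $h^{1/2}x\mapsto\xi x$ extends to a contraction commuting with the right action of $M$.
\item[(d)] An element $f$ of $L^1(M)$ lies in $L^1(\D)$ precisely when $tr(fx)=tr(f\E(x))$ for all $x\in M$. Hence if $A+A^*=A_0+\D+A_0^*$ is weak*-dense, every $f$ annihilating both $A_0$ and $A_0^*$ lies in $L^1(\D)$.
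\end{itemize}
\end{remark}

\begin{lemma}\label{proj}
Suppose that {\rm (U)} holds. Given $\rho\in L^2(M)$, let $K$ be the closure of $\{(h^{1/2}a,\rho a):a\in A\}$ in $L^2(M)\oplus L^2(M)$, and let $(\alpha,\beta)$ be the orthogonal projection of $(h^{1/2},0)$ onto $K$. Then
$$\|\alpha-h^{1/2}\|_2^2+\|\beta\|_2^2\leq\|\rho\|_2^2,$$
and each of $\alpha$ and $\beta$ has the form $ch^{1/2}$ with $c$ a contraction in $M$.
\end{lemma}

\begin{proof}
Write $v=(h^{1/2},0)$ and $w=(\alpha,\beta)$. The inequality says that $w$ is at least as close to $v$ as is the point $(h^{1/2},\rho)$ of $K$.

For the second claim it suffices, by Remark \ref{facts}(c), to show that $f=\alpha^*\alpha+\beta^*\beta$ satisfies $f\leq h$. For $a\in A$ the vector $wa=(\alpha a,\beta a)$ lies in $K$, so that
\begin{equation}\label{normal}
tr(fa)=\langle wa,w\rangle=\langle wa,v\rangle .
\end{equation}
If $a\in A_0$, the last term is $\langle\alpha a,h^{1/2}\rangle=0$, because $\alpha a\in[h^{1/2}A_0]_2$ and $\varphi$ vanishes on $A_0$. So $f\in L^1(\D)$ by (U). Now let $x\in M^+$ and $d=\E(x)^{1/2}$. Taking $a=d^2$ in \eqref{normal} gives $\|wd\|^2=\langle wd,vd\rangle$, whence $\|wd\|\leq\|vd\|$. Therefore
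\[
tr(fx)=tr(fd^2)=\|wd\|^2\leq\|vd\|^2=\varphi(d^2)=\varphi(x).\qedhere
\]
\end{proof}

\begin{proposition}\label{bounded}
Suppose that {\rm (U)} holds.
\begin{itemize}
\item[(1)] If $X$ is a right invariant subspace, then $X\cap Mh^{1/2}$ is dense in $X$.
\item[(2)] If $y\in M$, and either $h^{1/2}y\in[h^{1/2}A]_2$ or $yh^{1/2}\in[Ah^{1/2}]_2$, then $y\in A$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $\xi\in X$ and $\varepsilon>0$. Choose $m\in M$ with $\|\xi-mh^{1/2}\|_2<\varepsilon$, and then a number $N>\|m\|$. Apply Lemma \ref{proj} to $\rho=N^{-1}(\xi-mh^{1/2})$. The bounded map $(\zeta_1,\zeta_2)\mapsto m\zeta_1+N\zeta_2$ sends $(h^{1/2}a,\rho a)$ to $\xi a$, and so maps $K$ into $X$. Hence $\xi'=m\alpha+N\beta$ belongs to $X\cap Mh^{1/2}$, and
$$\|\xi'-\xi\|_2=\|m(\alpha-h^{1/2})+N\beta-N\rho\|_2\leq 3N\|\rho\|_2<3\varepsilon .$$

(2) Suppose that $h^{1/2}a_n\to h^{1/2}y$ with $a_n\in A$, and let $X$ be right invariant. For $\xi\in X\cap Mh^{1/2}$ we have $\xi y=\lim_n\xi a_n\in X$, so $Xy\subset X$ by (1). Now let $g\in L^1(M)$ annihilate $A$, and write $g=\eta^*\xi$ with $\xi,\eta\in L^2(M)$. Then $\eta$ is orthogonal to the right invariant subspace $[\xi A]_2$, which contains $\xi y$. Thus $tr(gy)=0$. As $A$ is weak*-closed, the Hahn--Banach theorem gives $y\in A$.

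The other case follows on taking adjoints, since $A^*$ also satisfies the standing assumption and (U).
\end{proof}

Arveson \cite{AIOA} asked whether a weak*-closed subdiagonal algebra must be maximal. This was proved by Exel \cite{Exel} in the finite case, and by Xu \cite{Xu} for algebras invariant under the modular group. We know of no earlier proof without some such restriction, and so record the following consequence, although the next section does not depend on it.

\begin{corollary}\label{max}
Suppose that $A+A^*$ is weak*-dense in $M$. If $B\supset A$ is a subalgebra of $M$ on which $\E$ is multiplicative, then $B=A$.
\end{corollary}

\begin{proof}
A positive functional which annihilates $A_0$ also annihilates $A_0^*$, so (U) holds by Remark \ref{facts}(d). For $y\in B$ and $a\in A_0$ we have $\langle h^{1/2}y,h^{1/2}a^*\rangle=\varphi(\E(ya))=0$. Thus $h^{1/2}B$, and in particular $h^{1/2}A$, is orthogonal to $h^{1/2}A_0^*$. Since $A+A_0^*$ is weak*-dense, $L^2(M)=[h^{1/2}A]_2\oplus[h^{1/2}A_0^*]_2$. Hence $h^{1/2}B\subset[h^{1/2}A]_2$, and Proposition \ref{bounded}(2) applies.
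\end{proof}

\begin{remark}
The corollary remains true for an arbitrary von Neumann algebra $M$ with a faithful normal expectation $\E$ onto $\D$. Indeed, if $e\in\D$ is the support of a normal state $\psi$ of $\D$, then $\psi\circ\E$ is faithful on $eMe$, and the corollary gives $eBe=eAe\subset A$. These projections $e$ form a net increasing to $1$, so $B\subset A$.
\end{remark}

\section{Characterisations of maximal subdiagonality}

Modular invariance is needed only to move $h^{1/2}$ from one side of $A$ to the other. That this can be done is known (see \cite[Theorem 2.1]{Ji} and \cite[\S 1]{Lab}), and we recall the usual smoothing argument.

\begin{lemma}\label{sides}
If $A$ is analytically conditioned, then $\cH^2(A)=[Ah^{1/2}]_2$ and $\cH_0^2(A)=[A_0h^{1/2}]_2$.
\end{lemma}

\begin{proof}
Let $S$ be $A$ or $A_0$. It is weak*-closed, and it is invariant under $\sigma^\varphi$ because a $\varphi$-preserving expectation commutes with $\sigma^\varphi$. For $a\in S$, the elements $a_n=\sqrt{n/\pi}\int_{\mathbb{R}}e^{-ns^2}\sigma^\varphi_s(a)\,ds$ converge weak* to $a$. They are entire analytic, with $\sigma^\varphi_z(a_n)=\sqrt{n/\pi}\int_{\mathbb{R}}e^{-n(s-z)^2}\sigma^\varphi_s(a)\,ds\in S$. Hence
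$$h^{1/2}a_n=\sigma^\varphi_{-i/2}(a_n)h^{1/2}\in Sh^{1/2},\qquad a_nh^{1/2}=h^{1/2}\sigma^\varphi_{i/2}(a_n)\in h^{1/2}S.$$
Taking weak limits in $L^2(M)$ shows that $[h^{1/2}S]_2=[Sh^{1/2}]_2$.
\end{proof}

We can now give the proof of Labuschagne's theorem.

\begin{theorem}\label{main}
For an analytically conditioned subalgebra $A$ of $M$, these three conditions are equivalent.
\begin{itemize}
\item[(i)] $A$ is maximal subdiagonal.
\item[(ii)] Whenever $X\subset L^2(M)$ is a right invariant subspace with right wandering subspace $W$, we have $W^*W\subset L^1(\D)$ and $W^*(X\ominus[WA]_2)=(0)$.
\item[(iii)] $L^2(M)=\cH^2(A)\oplus\cH^2_0(A)^*$, and $A$ has the unique normal state extension property {\rm (U)}.
\end{itemize}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii). Let $w\in W$, $\xi\in X$ and $f=w^*\xi$. For $a\in A$,
$$tr(fa)=\langle\xi a,w\rangle\quad\text{and}\quad tr(fa^*)=\langle\xi,wa\rangle .$$
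The first formula shows that $f$ annihilates $A_0$. If $\xi\in W$, the second shows that $f$ annihilates $A_0^*$, and so $f\in L^1(\D)$ by Remark \ref{facts}(d). If instead $\xi\perp[WA]_2$, it shows that $f$ annihilates $A^*$. Then $f=0$, since $A_0+A^*=A+A^*$ is weak*-dense.

\smallskip
(ii)$\Rightarrow$(iii). If $f\in L^1(M)^+$ annihilates $A_0$, then $f^{1/2}\perp f^{1/2}A_0$. So $f^{1/2}$ lies in the right wandering subspace of $[f^{1/2}A]_2$, and (ii) gives $f\in L^1(\D)$. This is (U).

Next let $X=L^2(M)\ominus\cH_0^2(A)^*$. By Lemma \ref{sides} we have $\cH_0^2(A)^*=[h^{1/2}A_0^*]_2$, so
$$X=\{\xi\in L^2(M):\xi A_0\perp h^{1/2}\}.$$
From this description, $X$ is right invariant and $h^{1/2}$ lies in its right wandering subspace $W$. In particular $\cH^2(A)\subset X$. For $w\in W$, (ii) gives $h^{1/2}w\in L^1(\D)$, so that $w\perp h^{1/2}\ker\E$. As $L^2(M)=[h^{1/2}\D]_2\oplus[h^{1/2}\ker\E]_2$, it follows that $W\subset[h^{1/2}\D]_2$, and hence that $[WA]_2\subset\cH^2(A)$. Any $\xi\in X\ominus\cH^2(A)$ therefore satisfies $h^{1/2}\xi=0$ by (ii), and so is zero. Thus $X=\cH^2(A)$.

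\smallskip
(iii)$\Rightarrow$(i). Fix $x\in M^+$. For $t>0$, apply Lemma \ref{proj} to $\rho=(tx)^{1/2}h^{1/2}$. In this case
$$K=\{(\zeta,(tx)^{1/2}\zeta):\zeta\in\cH^2(A)\},$$
so $\beta=(tx)^{1/2}\alpha$. The lemma provides a contraction $c_t\in M$ with
\begin{equation}\label{ct}
\alpha=c_th^{1/2}\in\cH^2(A),\qquad \|(c_t-1)h^{1/2}\|_2^2\leq t\varphi(x).
\end{equation}
By Lemma \ref{sides} and Proposition \ref{bounded}(2), $c_t\in A$.

Put $z_t=c_t-1+txc_t$. The orthogonality of $(\alpha-h^{1/2},\beta)$ to $K$ says that $z_th^{1/2}=\alpha-h^{1/2}+tx\alpha$ is orthogonal to $\cH^2(A)$. By (iii), its adjoint $h^{1/2}z_t^*$ lies in $\cH_0^2(A)$, and so $z_t^*\in A$, again by Proposition \ref{bounded}(2). Consequently
$$xc_t=t^{-1}(1-c_t+z_t)\in A+A^*.$$
Now let $t\to0$. By \eqref{ct} the contractions $c_t$ converge to $1$ pointwise on the dense subspace $h^{1/2}M$ of $L^2(M)$, and hence strongly. So $xc_t\to x$ weak*. Since $M^+$ spans $M$, we conclude that $A+A^*$ is weak*-dense in $M$.
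\end{proof}

\end{document}
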